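\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\gb}{\bar g}
\newcommand{\gh}{\hat g}
\newcommand{\Ec}{\mathcal{E}}

\title[Instantaneously complete Ricci flows in codimension two]{Instantaneously complete Ricci flows and singularities of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the complement of any closed submanifold of codimension two in a closed Riemannian manifold is the initial data of an instantaneously complete Ricci flow. The solution has finite volume and curvature at most $K/t$, and it develops a cusp whose cross-section carries the Ricci flow of the submanifold. The initial metric may also have an edge singularity of any cone angle along the submanifold, and we show that every such singularity can alternatively be smoothed by the flow. No curvature sign, symmetry, or K\"ahler structure is assumed. Both solutions are unique among those with the same asymptotics as $t\searrow0$.
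\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g_0)$ be a Riemannian manifold of dimension $n$. If $g_0$ is complete and has bounded curvature, the Ricci flow
\begin{equation}\label{eq:rf}
\partial_t g=-2\Rc(g)
\end{equation}
has a short-time solution starting at $g_0$ \cite{Shi}. By the theorem of Chen and Zhu \cite{CZ}, two complete solutions of bounded curvature which agree at one time agree at all later times. On surfaces much more is true. Giesen and Topping \cite{GT,Top} showed that any metric, complete or not, has exactly one \emph{instantaneously complete} evolution, that is, one which is complete for all $t>0$. A punctured surface, for example, responds by growing a hyperbolic cusp at each puncture.

In \cite{Kot}, Kotschwar asks how much of this theory survives in higher dimensions, and what can be said about solutions whose curvature is bounded by $K/t$. For complete initial metrics there has been substantial progress. Solutions of this type exist under lower curvature bounds and noncollapsing \cite{BCRW,ST}, Lee \cite{Lee} has proved that they are unique, and Huang and Peng \cite{HP1} have obtained uniqueness theorems with no curvature assumption on the competing solution. See \cite{FLS} for uniqueness from singular data of nonnegative curvature.

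This paper concerns incomplete initial metrics. The analogue of a puncture is a submanifold of codimension two, such as a link in a three-manifold. In the K\"ahler category, flows with cusps along a divisor have been studied in \cite{LZ,CLS,DGL}, and \cite{HP2} treats the uniqueness of instantaneously complete Chern--Ricci flows. There, as on surfaces, the flow reduces to a scalar equation. To our knowledge no corresponding existence theorem is known for general Riemannian metrics.

\subsection{Methods of construction}
A natural way to flow a singular metric is to glue in an expanding soliton. Gianniotis and Schulze \cite{GS} did this for isolated singularities modeled on positively curved cones. Lavoyer \cite{Lav}, whose work is the closest to ours, did it for singularities along a closed curve modeled on the product of a line and a positively curved cone. Flows which retain the singularity are constructed in \cite{MRS,Ver}.

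The arguments of \cite{GS,Lav} draw their stability from the positive curvature of the soliton. The solitons which open a cusp, or which smooth a cone angle larger than $2\pi$, are negatively curved, and the cusp is collapsed. On them the maximum principle allows a perturbation to grow like $t$. The errors of the gluing have size $t^{1/2}$, so this is not good enough. We show that the true rate of growth is smaller than every positive power of $t$.

\subsection{Solutions modeled on expanding surfaces}
Let $N$ be a closed manifold, let $\Sigma\subset N$ be a closed embedded submanifold of codimension two, and put $M=N\setminus\Sigma$. Identify a neighborhood of $\Sigma$ with a disc bundle in a Euclidean plane bundle over $\Sigma$ carrying a metric connection. In a local trivialization, let $z=|z|e^{i\theta}$ be the fiber coordinate and $A$ the connection form. Given $\beta>0$ and a metric $g_\Sigma$ on $\Sigma$, set $\varrho=|z|^\beta$ and
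\[
g_*=d\varrho^2+\beta^2\varrho^2(d\theta+A)^2+g_\Sigma .
\]
This is globally defined, even if the bundle is not orientable. We call a smooth metric $g_0$ on $M$ an \emph{edge metric of angle $2\pi\beta$} if there is $\mu\in(0,1]$ such that, near $\Sigma$,
\begin{equation}\label{eq:edge}
|\nabla_{g_*}^k(g_0-g_*)|_{g_*}\le C_k\varrho^{\mu-k},\qquad k\ge0 .
\end{equation}
Every smooth metric on $N$ is an edge metric with $\beta=\mu=1$, via the normal exponential map. Its pull-back to an $m$-fold cyclic cover branched along $\Sigma$, as in the examples of Gromov and Thurston \cite{GrT}, is an edge metric with $\beta=m$. The angle may differ between the components of $\Sigma$; we suppress this in the notation.

\begin{theorem}\label{thm:cusp}
Let $g_0$ be an edge metric of any angle, for instance the restriction to $M$ of a smooth metric on $N$. There are $T,K>0$ and a smooth solution $g(t)$ of \eqref{eq:rf} on $M\times[0,T]$ with $g(0)=g_0$ such that, for every $t\in(0,T]$:
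\begin{enumerate}
\item[(a)] $g(t)$ is complete, has finite volume, and satisfies $|\Rm(g(t))|\le K/t$;
\item[(b)] $g(t)$ is asymptotic at infinity, on local covers, to the product of the hyperbolic plane of curvature $-1/(2t)$ with $(\Sigma,g_\Sigma(t))$, where $g_\Sigma(t)$ is the Ricci flow starting at $g_\Sigma$.
\end{enumerate}
\end{theorem}

The precise meaning of (b) is given in Section \ref{ssec:cusp}. The same argument allows us to fill the singularity in.

\begin{theorem}\label{thm:smooth}
Let $g_0$ be an edge metric of any angle. There are $T,K>0$, a smooth solution $g(t)$ of \eqref{eq:rf} on $N\times(0,T]$ with $|\Rm(g(t))|\le K/t$, and an open embedding $\iota:M\to N$ such that $\iota^*g(t)$ extends smoothly to $M\times[0,T]$ with value $g_0$ at $t=0$.
\end{theorem}

We refer to these as the \emph{cusped} and the \emph{filled} case, and write $N_+=M$ in the first and $N_+=N$ in the second. In each case we define an explicit family of metrics $\gb(t)$ on $N_+$ in \eqref{eq:gbar} below. A solution $g'(t)$ on $N_+\times(0,T']$ is \emph{asymptotic to $\gb$} if there are $a,C>0$ and diffeomorphisms $\Psi_t$ of $N_+$ such that
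\begin{equation}\label{eq:asym}
\sum_{k=0}^3t^{k/2}\big|\nabla_{\gb(t)}^k\big(\Psi_t^*g'(t)-\gb(t)\big)\big|_{\gb(t)}\le Ct^a
\end{equation}
for all small $t$. In the cusped case we also require that $\Psi_t\to\operatorname{id}$ pointwise as $t\searrow0$.

\begin{theorem}\label{thm:unique}
The solutions of Theorems \ref{thm:cusp} and \ref{thm:smooth} can be taken asymptotic to $\gb$. For all small $t$, any other solution asymptotic to $\gb$ is then equal to $g(t)$ in the cusped case, and is the pull-back of $g(t)$ by a fixed diffeomorphism in the filled case.
\end{theorem}

\begin{corollary}
Let $g_0$ be a smooth metric on $N$. Every isometry of $(N,g_0)$ which preserves $\Sigma$ is an isometry of the instantaneously complete solution $g(t)$.
\end{corollary}
\begin{proof}
Such an isometry $\psi$ preserves the normal exponential map and the normal connection, and hence $\gb$. So $\psi^*g(t)$ is asymptotic to $\gb$, and equals $g(t)$ for small $t$ by Theorem \ref{thm:unique}. It does so for all $t\le T$ by \cite{CZ}.
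\end{proof}

Our uniqueness statement is weaker than Topping's for surfaces. We do not prove that $g(t)$ is the only instantaneously complete solution when $n\ge3$.

\section{Preliminaries}
We begin with the two-dimensional models. These solitons are well known (see, e.g., \cite{BM}), and we record them in a convenient form. Put $p_0=0$ in the cusped case and $p_0=1$ in the filled case. The function $p\mapsto(\beta-p)e^{p/\beta}$ is strictly decreasing on $[0,\infty)$, so
\begin{equation}\label{eq:p}
(\beta-p)e^{p/\beta}=(\beta-p_0)e^{p_0/\beta}e^{-\varphi^2/4\beta^2}
\end{equation}
defines a function $p(\varphi)$, $\varphi\ge0$, with values between $p_0$ and $\beta$. Let $\varphi(\sigma)$, $\sigma\in\RR$, be a positive solution of $\varphi'=\varphi\,p(\varphi)$. Since $p-\beta$ is integrable as $\sigma\to\infty$, we may translate $\sigma$ so that $\varphi e^{-\beta\sigma}\to\beta$. On $\CC\setminus\{0\}$ define
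\[
\gamma(t)=t\varphi(\sigma)^2(d\sigma^2+d\theta^2),\qquad \sigma=\beta^{-1}\log(\varrho/\sqrt t),
\]
where $d\sigma=d\log|z|$. Let $\gamma_0=d\varrho^2+\beta^2\varrho^2d\theta^2$ be the flat cone.

\begin{lemma}\label{lem:model}
The family $\gamma(t)$ solves \eqref{eq:rf}, and has the following properties.
\begin{enumerate}
\item[(a)] Its scalar curvature does not change sign, and $-1\le tR\le C$.
\item[(b)] On $\{\varrho\ge\sqrt t\}$, the difference $\gamma(t)-\gamma_0$ and its scale-invariant derivatives are $O(e^{-\varrho^2/8t})$.
\item[(c)] If $p_0=1$, then $\gamma(t)$ extends to a smooth metric on $\CC$.
\item[(d)] If $p_0=0$, then $|\sigma|\varphi\to\sqrt2$ and $\varphi^{(k)}=O(|\sigma|^{-k-1})$ as $\sigma\to-\infty$. In particular, $\gamma(t)$ is complete and has finite area near the puncture.
\end{enumerate}
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:p} in $\sigma$ gives $2p'=\varphi^2(1-p/\beta)$. Hence
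\[
R=-\frac{2p'}{t\varphi^2}=\frac{p/\beta-1}{t}=-\partial_t\log(t\varphi^2).
\]
This is \eqref{eq:rf}, and it proves (a). Part (b) follows from \eqref{eq:p} and $(\log\varphi-\beta\sigma)'=p-\beta$.

If $p_0=1$, then $p$ is a smooth function of $\varphi^2$. So $\varphi^2e^{-2\sigma}$ is a smooth positive function of $e^{2\sigma}$, which gives (c). If $p_0=0$, then $p$ is smooth in $\varphi$ and $p=\varphi/\sqrt2+O(\varphi^2)$. Thus $(1/\varphi)'\to-1/\sqrt2$ and $\varphi^{(k)}=O(\varphi^{k+1})$, which gives (d).
\end{proof}

Fix a small $\varrho_0>0$. Let $\chi(\varrho)$ be a cutoff function equal to $1$ on $[0,\varrho_0]$ and supported in $[0,2\varrho_0)$. Let $\eta$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $4t<\varrho_0^2$ define
\begin{gather}
G(t)=t\varphi(\sigma)^2\big(d\sigma^2+(d\theta+A)^2\big)+g_\Sigma,\nonumber\\
\gb(t)=g_0+\chi(\varrho)\big(G(t)-g_*\big)-\big(1-\eta(\varrho/\sqrt t)\big)(g_0-g_*).\label{eq:gbar}
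\end{gather}
Then $\gb=G$ on $\{\varrho\le\sqrt t\}$. By \eqref{eq:edge} and Lemma \ref{lem:model}, if $\varrho_0$ and $t$ are small, $\gb(t)$ is a complete metric of finite volume on $N_+$, uniformly equivalent to $G(t)$ on $\{\varrho\le\varrho_0\}$. It is smooth on $M\times[0,T]$, with $\gb(0)=g_0$.

From now on, norms and covariant derivatives refer to $\gb(t)$ unless otherwise stated. We write $V=\mathcal O(t^a)$ if $|\nabla^k\partial_t^jV|\le C_{k,j}t^{a-k/2-j}$ for all $k$ and $j$, and we set $\Ec(g)=\partial_tg+2\Rc(g)$.

\begin{lemma}\label{lem:approx}
We have
\[
\Rm(\gb)=\mathcal O(t^{-1}),\qquad \partial_t\gb=\mathcal O(t^{-1}),\qquad \Ec(\gb)=\mathcal O(t^{\mu/2-1}).
\]
Moreover, let $x_i\in N_+$ and $t_i\to0$. After passing to a subsequence and pulling back by local diffeomorphisms centered at $x_i$, the families $t_i^{-1}\gb(t_it)$, $t\in(0,1]$, converge locally smoothly to one of the following:
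\begin{enumerate}
\item[(i)] static Euclidean space;
\item[(ii)] $P(t)=\gamma(t)+|dy|^2$, where $y\in\RR^{n-2}$;
\item[(iii)] $2tY^{-2}(dX^2+dY^2)+|dy|^2$ on $\{Y>0\}$.
\end{enumerate}
In case \textup{(iii)} the local diffeomorphisms are periodic in $X$, with periods tending to zero.
\end{lemma}
\begin{proof}
The substitution $\theta'=\beta\theta$ identifies $g_*$ locally with a metric that is smooth across $\Sigma$. So its curvature is bounded together with all derivatives, and \eqref{eq:edge} gives
\begin{equation}\label{eq:g0}
|\nabla_{g_0}^k\Rm(g_0)|_{g_0}\le C_k\varrho^{\mu-2-k}.
\end{equation}
On $\{\varrho\ge\varrho_0\}$ the difference $\gb-g_0$ vanishes to infinite order in $t$, and the estimates are clear.

To treat $\{\varrho\le\varrho_0\}$, fix $t_0=\lambda^2$ and a point of $\Sigma$. Take normal coordinates $y$ there, and a trivialization in which $A$ vanishes at that point. Replace $(\varrho,y,t)$ by $(\lambda\varrho,\lambda y,\lambda^2t)$ and multiply all metrics by $\lambda^{-2}$. This leaves $\sigma$ unchanged. We work where $y$ is bounded and $t$ lies in a compact subset of $(0,1]$. All estimates in this proof include derivatives and are measured with $P(t)$.

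The tensors $A$ and $g_\Sigma-|dy|^2$ are now $O(\lambda^2)$, and the form $t\varphi^2d\theta$ is $O(1+\varrho)$. Hence $G-P=O(\lambda^2(1+\varrho))$. Since $\gb=G+\eta\,(g_0-g_*)$ in this region, \eqref{eq:edge} yields
\begin{equation}\label{eq:close}
\gb-P=O\big(\lambda^\mu(1+\varrho)\big).
\end{equation}
As $\Ec(P)=0$, we obtain $\Ec(\gb)=O(\lambda^\mu)$ for $\varrho\le2$.

For $2\le\varrho\le\varrho_0/\lambda$, let $P_0=\gamma_0+|dy|^2$, which is flat, and write
\begin{gather*}
\gb=P_0+B+V+V',\qquad B=g_0-P_0,\qquad V=P-P_0,\\
V'=(t\varphi^2-\beta^2\varrho^2)(2\,d\theta\,A+A^2).
\end{gather*}
Here $B=O(\lambda^\mu\varrho)$, $V=O(e^{-\varrho^2/8})$ and $V'=O(\lambda^2)$. Also, $|B|$ is small and the derivatives of $B$ are bounded, because $\lambda\varrho\le\varrho_0$. The operator $\Ec$ is a smooth function of the jets of the metric and vanishes at $P_0$. Therefore
\[
\Ec(P_0+B+V)-\Ec(P_0+B)-\Ec(P_0+V)=O(\lambda^\mu\varrho\,e^{-\varrho^2/8})=O(\lambda^\mu).
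\]
Now $\Ec(P_0+V)=0$, and $\Ec(P_0+B)=2\Rc(g_0)=O(\lambda^\mu)$ by \eqref{eq:g0}. So $\Ec(\gb)=O(\lambda^\mu)$ here as well. The same decompositions bound $\Rm(\gb)$ and $\partial_t\gb$. Scaling back gives the three estimates.

If $\varrho(x_i)/\sqrt{t_i}\to\infty$, then \eqref{eq:g0} and Lemma \ref{lem:model}(b) give the limit (i). If this ratio stays bounded, and in the cusped case also stays away from zero, then \eqref{eq:close} gives (ii). In the remaining case let $\ell_i=-\log|z(x_i)|\to\infty$ in the rescaled coordinates, and put $z=e^{-\ell_iY+i\ell_iX}$. Then \eqref{eq:close} and Lemma \ref{lem:model}(d) give (iii), with periods $2\pi/\ell_i$.
\end{proof}

\section{Evolution equations}
We look for a solution $\gh=\gb+h$ of the Ricci--DeTurck equation \cite{DeT}
\[
\partial_t\gh=-2\Rc(\gh)+\mathcal L_W\gh,\qquad W^k=\gh^{ij}\big(\Gamma_{ij}^k(\gh)-\Gamma_{ij}^k(\gb)\big).
\]
In terms of $h$ it reads
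\begin{equation}\label{eq:h}
(\partial_t-\Delta_L)h=-\Ec(\gb)+Q(h).
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian of $\gb(t)$, and
\[
Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h,
\]
with coefficients depending smoothly on $h$ for $|h|\le1/2$. The following Liouville theorem for the linearized equation is the main point. We write $\Box=\partial_t-\Delta$.

\begin{lemma}\label{lem:liouville}
Let $a>0$, and let $h$ solve $\partial_th=\Delta_Lh$ for $t\in(0,1]$ on one of the flows \textup{(i)--(iii)}, with $|h|\le t^a$. In case \textup{(iii)} assume that $h$ is independent of $X$. Then $h\equiv0$.
\end{lemma}
\begin{proof}
Each flow is the product of a surface with $\RR^{n-2}$. It is complete with bounded curvature on every interval $[s,1]$, $s>0$, so the maximum principle applies there to bounded functions.

Write $h=\tau+q+k$. Here $\tau$ and $q$ are the pure-trace and trace-free parts of the surface block, and $k$ consists of the remaining components. This splitting is parallel and independent of $t$, so each part solves the equation. For any solution, $\Box|h|^2=-2|\nabla h|^2+4\langle\Rm(h),h\rangle$. The curvature acts on the three parts by $R/2$, $-R/2$ and $0$. Thus
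\begin{equation}\label{eq:parts}
\Box|\tau|\le R|\tau|,\qquad \Box|q|^2=-2|\nabla q|^2-2R|q|^2,\qquad \Box|k|^2\le0,
\end{equation}
where the first inequality holds wherever $\tau\ne0$.

The last inequality gives $|k(t)|\le s^a$ for all $s<t$, so $k=0$. For $\tau$, put $b=a/2$ and $w=t^b(1+b+tR)$. Then $w\ge bt^b$, since $tR\ge-1$. From $\Box R=R^2$ we obtain
\[
\Box w-Rw=b(1+b)t^{b-1}>0 .
\]
Hence $|\tau|\le b^{-1}s^{a-b}w$ for $t\ge s$, and $\tau=0$.

It remains to treat $q$. If $R\ge0$, then $\Box|q|^2\le0$, and $q=0$ as before. In case (iii), the orthonormal frame parallel to $\partial_X,\partial_Y$ rotates at rate $(2t)^{-1/2}$ along the horocycles $\{Y=\mathrm{const}\}$. The components of $q$ in this frame do not depend on $X$, so $|\nabla q|^2\ge2|q|^2/t$. Since $R=-1/t$, we again have $\Box|q|^2\le0$.

We are left with case (ii) and $R\le0$. We first show that $q$ decays along the conical end. By Lemma \ref{lem:model}(b), there is $L$ such that on $D=\{\varrho\ge L\sqrt t\}$ we have
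\[
-R\le b/t\quad\text{and}\quad \Delta\varrho^{-2}\le t^{-1}\varrho^{-2}.
\]
On $D$, the function $|q|$ is then a subsolution of $\Box-b/t$, while $t^{a+1}\varrho^{-2}$ and $t^b$ are supersolutions. Comparing on $\partial D$ and at time $s$ gives $|q|\le L^2t^{a+1}\varrho^{-2}+s^bt^b$ on $D\cap\{t\ge s\}$. Letting $s\to0$,
\[
|q|\le L^2t^{a+1}\varrho^{-2}\quad\text{on }D.
\]
The region $\{\varrho\le L\sqrt t\}$ of the surface has area $Ct$. Integrating over the surface factor, we get
\begin{equation}\label{eq:f}
f(y,t):=\int|q|^2\,d\mu_{\gamma(t)}\le Ct^{1+2a}.
\end{equation}
Interior estimates give the same spatial decay for the derivatives of $q$. So we may differentiate under the integral and integrate by parts.

For a trace-free symmetric tensor on a surface, Koiso's identity \cite{Koi} takes the form
\[
\int\big(|\nabla^\gamma q|^2+R|q|^2\big)\,d\mu_\gamma=2\int|\operatorname{div}_\gamma q|^2\,d\mu_\gamma\ge0 .
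\]
Combining this with \eqref{eq:parts} and $\partial_t\,d\mu_\gamma=-R\,d\mu_\gamma$, we find
\[
(\partial_t-\Delta_y)f=\int\big(-2|\nabla q|^2-3R|q|^2\big)\,d\mu_\gamma\le-\int R|q|^2\,d\mu_\gamma\le\frac ft .
\]
Thus $\sup_yf(y,t)/t$ is nonincreasing in $t$. By \eqref{eq:f} it tends to zero as $t\searrow0$, and so $q=0$.
\end{proof}

A blow-up argument transfers this to $\gb$. As in Bamler's work on hyperbolic cusps \cite{Bam}, only invariant tensors matter far out in the cusp.

\begin{proposition}\label{prop:linear}
For every $a>0$ there are $T_0,C>0$ with the following property. If $0<s<T\le T_0$, and $h$ and $F$ are bounded tensors with $(\partial_t-\Delta_L)h=F$ on $N_+\times[s,T]$, then
\[
\sup t^{-a}|h|\le C\Big(s^{-a}\sup|h(s)|+\sup t^{1-a}|F|\Big).
\]
\end{proposition}
\begin{proof}
Otherwise there are solutions $h_i$ on $[s_i,T_i]$, with $T_i\to0$, for which the left side equals $1$ and the expression in parentheses tends to zero. Choose $(x_i,t_i)$ with $t_i^{-a}|h_i(x_i,t_i)|\ge1/2$.

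By Lemma \ref{lem:approx}, $\Box|h_i|^2\le Ct^{-1}|h_i|^2+2|F_i||h_i|$. The maximum principle gives
\[
\sup|h_i(t_i)|\le(t_i/s_i)^C\Big(\sup|h_i(s_i)|+\int_{s_i}^{t_i}\sup|F_i|\,dt\Big).
\]
It follows that $t_i/s_i\to\infty$.

Pull back $t_i^{-a-1}h_i(t_it)$ by the maps of Lemma \ref{lem:approx}. With respect to $t_i^{-1}\gb(t_it)$, these tensors have norm at most $t^a$, and their forcing terms tend to zero locally uniformly. By interior $L^p$ estimates they subconverge locally uniformly to a solution of $\partial_th=\Delta_Lh$ on one of the flows (i)--(iii), defined for $t\in(0,1]$. The limit is nonzero and satisfies $|h|\le t^a$. In case (iii) it is independent of $X$, because the periods tend to zero. This contradicts Lemma \ref{lem:liouville}.
\end{proof}

\section{The fixed-point argument}
By Lemma \ref{lem:approx}, the families $t_0^{-1}\gb(t_0t)$, $t\in[\frac14,1]$, have uniformly controlled coefficients in the exponential charts of $t_0^{-1}\gb(t_0)$ of a fixed small radius. These charts need not be injective.

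For a symmetric $2$-tensor $h$ on $N_+\times[s,T]$, let $\|h\|_{k,a}$ be the least $C$ with the following property: for every $t_0\in[s,T]$ and every such chart, the parabolic $C^{k,1/2}$ norm of $t_0^{-1}h(t_0t)$ over $\max\{\frac12,s/t_0\}\le t\le1$ is at most $Ct_0^a$. We use the same notation on $(0,T]$, and write $|h(s)|_{2,a}$ for the corresponding spatial norm at $t_0=s$.

For $s>0$ the linear Cauchy problem has a bounded solution, obtained by exhaustion. Proposition \ref{prop:linear} and the Schauder estimates give, for small $T$ and uniformly in $s$,
\begin{equation}\label{eq:schauder}
\|h\|_{2,a}\le C\big(|h(s)|_{2,a}+\|(\partial_t-\Delta_L)h\|_{0,a-1}\big).
\end{equation}
The form of $Q$ shows that, for any $b$, and provided $T^a\|h\|_{2,a}$ and $T^a\|h'\|_{2,a}$ are small,
\begin{equation}\label{eq:Q}
\|Q(h)-Q(h')\|_{0,b-1}\le CT^a\big(\|h\|_{2,a}+\|h'\|_{2,a}\big)\|h-h'\|_{2,b}.
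\end{equation}

\begin{proposition}\label{prop:cauchy}
Let $0<a\le\mu/2$ and $\Lambda>0$. There are $T,C>0$ such that the following hold for every $s\in(0,T)$.
\begin{enumerate}
\item[(a)] If $h_s$ is smooth and $|h_s|_{2,a}\le\Lambda$, then \eqref{eq:h} has a solution on $[s,T]$ with $h(s)=h_s$ and $\|h\|_{2,a}\le C$.
\item[(b)] Any two solutions on $[s,T]$ with $\|h\|_{2,a},\|h'\|_{2,a}\le\Lambda$ satisfy
\[
\|h-h'\|_{2,a/2}\le Cs^{a/2}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:approx}, $\|\Ec(\gb)\|_{0,a-1}\le C$. Send $h$ to the solution of the linear equation with initial value $h_s$ and forcing $-\Ec(\gb)+Q(h)$. By \eqref{eq:schauder} and \eqref{eq:Q} with $b=a$, this is a contraction of a ball of radius $C(\Lambda+1)$ when $T$ is small. This proves (a).

For (b), apply \eqref{eq:schauder} to $h-h'$ with exponent $a/2$. The initial term is at most $C\Lambda s^{a/2}$. The forcing term is absorbed by \eqref{eq:Q} with $b=a/2$.
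\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorems \ref{thm:cusp}(a) and \ref{thm:smooth}]
Take $a=\mu/2$, and let $h^s$ be the solution of Proposition \ref{prop:cauchy}(a) with $h^s(s)=0$. By part (b), after decreasing $T$, the $h^s$ converge as $s\to0$ to a solution $h$ on $N_+\times(0,T]$ with $\|h\|_{2,a}\le C$. Interior estimates then give
\begin{equation}\label{eq:hest}
h=\mathcal O(t^a),\qquad W=\mathcal O(t^{a-1/2}).
\end{equation}
So $\gh=\gb+h$ is complete, has finite volume, and has curvature at most $K/t$.

We claim that $h$ is smooth on $M\times[0,T]$. Work in a relatively compact open subset of $M$, using the norm and connection of $g_0$. There $\gb$ is smooth up to $t=0$. By Borel's lemma there is a smooth tensor $h_\infty$ with $h_\infty(0)=0$ which solves \eqref{eq:h} to infinite order at $t=0$. Let $u=h-h_\infty$ and $\mathcal P=\partial_t-\gh^{ij}\nabla_i\nabla_j$. The lower-order terms of the equation are at most quadratic in $\nabla\gh$, so for every $m$
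\[
|\mathcal Pu|\le C\big(|u|+|\nabla u|+|\nabla u|^2\big)+C_mt^m .
\]
Since $u\to0$ uniformly as $t\searrow0$, for small $t$ we have
\[
\mathcal P|u|^2\le-|\nabla u|^2+C|u|^2+C_mt^m .
\]
For a spatial cutoff function $\zeta$, it follows that
\[
\mathcal P(\zeta^2|u|^2)\le C\sup_{\operatorname{supp}\zeta}|u|^2+C_mt^m .
\]
By the maximum principle, a bound $|u|^2\le Ct^j$ improves to $|u|^2\le Ct^{j+1}$ on any smaller compact set. So $u$ vanishes to infinite order at $t=0$. Its derivatives grow at most like powers of $1/t$, by \eqref{eq:hest}. By interpolation and the equation, they vanish to infinite order too. This proves the claim, and shows that $W$ is smooth on $M\times[0,T]$.

In the cusped case, let $\omega$ be a smooth proper function on $M$ equal to $\log\log(1/|z|)$ near $\Sigma$. There
\[
|d\omega|\le\frac{C}{\sqrt t\,\varphi(\sigma)\,\big|\log|z|\big|}.
\]
If $\sigma\ge-1$, then $\varphi\ge c$. If $\sigma\le-1$ and $t\le1$, then $\varphi\ge c/|\sigma|$ and $|\sigma|\le\big|\log|z|\big|$. Thus $|d\omega|\le Ct^{-1/2}$ on $M$, and
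\begin{equation}\label{eq:omega}
|d\omega(W)|\le Ct^{a-1}.
\end{equation}
The right side is integrable. So every trajectory of $-W$ stays in a compact subset of $M$, both forward in time and backward to $t=0$. The flow $\Phi_t$ of $-W$ with $\Phi_0=\operatorname{id}$ therefore consists of diffeomorphisms of $M$. Then $g(t)=\Phi_t^*\gh(t)$ is the required solution.

In the filled case, let $\Phi_t$ be the flow of $-W$ on $N\times(0,T]$ with $\Phi_T=\operatorname{id}$, and again put $g(t)=\Phi_t^*\gh(t)$. The trajectory starting from $x\in M$ at time zero stays in $M$ for a short time, and continues in the compact manifold $N$ up to time $T$. Let $\iota(x)$ be its endpoint. Then $\iota$ is an open embedding. The map $\Phi_t\circ\iota$ is smooth on $M\times[0,T]$ and is the identity at $t=0$. So $\iota^*g(t)$ extends smoothly with value $g_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
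By \eqref{eq:hest}, our solutions satisfy \eqref{eq:asym} with $\Psi_t=\Phi_t^{-1}$. Let $g'$ be another solution satisfying \eqref{eq:asym}. We may assume $a\le\mu/2$, and we decrease $T$ as needed. Then $g'$ is complete, with curvature at most $C/t$.

Let $h^s$ now be the solution of Proposition \ref{prop:cauchy}(a) with initial value $\Psi_s^*g'(s)-\gb(s)$. Let $\gh^s=\gb+h^s$, let $W^s$ be its DeTurck field, and let $\Phi^s_t$ be the flow of $-W^s$ with $\Phi^s_s=\operatorname{id}$. By \cite{CZ} and Proposition \ref{prop:cauchy}(b),
\begin{equation}\label{eq:compare}
\Psi_s^*g'(t)=(\Phi^s_t)^*\gh^s(t)\quad\text{on }[s,T],\qquad\|h^s-h\|_{2,a/2}\le Cs^{a/2}.
\end{equation}
In particular, $|W^s-W|\le Cs^{a/2}t^{(a-1)/2}$.

In the cusped case, $W^s$ satisfies \eqref{eq:omega} uniformly in $s$. So for each $x$ the trajectories $\Phi^s_t(x)$ lie in a fixed compact subset of $M$. On that set $W$ is smooth up to $t=0$, and Gronwall's inequality gives $\Phi^s_t(x)\to\Phi_t(x)$ as $s\to0$. Hence
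\[
d_{g'(t)}(x,x')=\lim_{s\to0}d_{g'(t)}(\Psi_sx,\Psi_sx')=\lim_{s\to0}d_{\gh^s(t)}(\Phi^s_tx,\Phi^s_tx')=d_{g(t)}(x,x'),
\]
and $g'(t)=g(t)$.

In the filled case, normalize $g$ by $\Phi_T=\operatorname{id}$ for the present value of $T$. Put
\[
\Theta_s=\Phi^s_T\circ\Psi_s^{-1},\qquad g^s(t)=\big(\Phi^s_t\circ(\Phi^s_T)^{-1}\big)^*\gh^s(t).
\]
By \eqref{eq:compare}, $\Theta_s^*g^s(t)=g'(t)$, and $g^s(t)\to g(t)$ uniformly for each $t>0$. Since $N$ is compact, the $\Theta_s$ subconverge to a map which is an isometry from $g'(t)$ to $g(t)$ for every $t\in(0,T]$.
\end{proof}

\subsection{The geometry of the cusp}\label{ssec:cusp}
It remains to prove Theorem \ref{thm:cusp}(b). Over a trivializing open subset of $\Sigma$, consider the local covering maps
\[
\pi_\ell(X,Y,y)=\big(e^{-\ell Y+i\ell X},\,y\big),\qquad Y>0 .
\]
We show that, locally smoothly as $\ell\to\infty$,
\begin{equation}\label{eq:cusp}
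\pi_\ell^*\big((\Phi_t)_*g(t)\big)\longrightarrow2tY^{-2}(dX^2+dY^2)+\gh_\Sigma(t).
\end{equation}
Here $\gh_\Sigma(t)$ is the Ricci--DeTurck flow on $\Sigma$ with initial and background metric $g_\Sigma$, which is isometric to $g_\Sigma(t)$.

By Lemma \ref{lem:model}(d), $\pi_\ell^*\gb(t)$ converges to
\[
H(t)=2tY^{-2}(dX^2+dY^2)+g_\Sigma .
\]
By \eqref{eq:hest}, $\pi_\ell^*h$ subconverges to a tensor $h_1$ which is independent of $X$. A change of trivialization replaces $X$ by $\pm X+\psi(y)/\ell$ for some function $\psi$. So the local limits define a tensor on $\{Y>0\}\times\Sigma'$, where $\Sigma'$ is the orientation cover of the normal bundle. This tensor solves \eqref{eq:h} with background $H$, and $\|h_1\|_{2,a}<\infty$. The same is true of $h_2=\gh_\Sigma(t)-g_\Sigma$, for small $T$.

The family $H$ satisfies the estimates of Lemma \ref{lem:approx}, and all its blow-up limits are of type (iii). Therefore Propositions \ref{prop:linear} and \ref{prop:cauchy}(b) hold, with the same proofs, for tensors on this background that are independent of $X$. After decreasing $T$, we obtain $\|h_1-h_2\|_{2,a/2}\le Cs^{a/2}$ on $[s,T]$ for every $s>0$. So $h_1=h_2$. The limit is thus independent of the subsequence, which proves \eqref{eq:cusp} and completes the proof of Theorem \ref{thm:cusp}.

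\end{document}
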